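# Nonparametric Identification of Demand from Price Instruments Alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nonparametric identification of differentiated product demand from market-level data is thought to require variation in product characteristics, either as instruments or as proxies. We show that no such variation is needed in the linear random-coefficients model with a nonparametric distribution of tastes. For every smooth model of this kind with at least two products, cost shifters identify market-specific price counterfactuals, provided the density of unobserved quality lies outside a negligible set. Conduct may be unknown, costs nonseparable, and cost and demand shocks dependent. One scalar shifter can suffice for any number of products. Neither completeness nor faithfulness is assumed. Under Bertrand pricing by single-product firms, Slutsky symmetry can replace the random-coefficients structure.

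## 1. Introduction

A cost shock moves a market along its demand curve. When there are several products and the goal is to predict a price change in one particular market, the literature has concluded that such shocks are not enough. Inverse demand depends on $J$ shares and $J$ prices, so Berry and Haile (2014) use $2J$ instruments, half of them exogenous product characteristics. Borusyak, Chen, Hull and Lei (2026, henceforth BCHL) show that these characteristics may be endogenous. The characteristics must still satisfy an index restriction and vary enough to serve as $J$ strong proxies for unobserved demand, a requirement that BCHL formalize as *faithfulness*.

Do characteristics have to vary at all? The case that they do rests on an example of Benkard and Berry (2006). If demand shocks are standard normal, rotating them by a price-dependent angle changes price effects but not the data, even when prices are randomized.

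We show that standard economic restrictions generically exclude every such reshuffling. Let consumer $i$ have utilities
$$u_{ij}=\delta_j-\alpha_iP_j+\varepsilon_{ij},\qquad u_{i0}=0, \tag{1}$$
where $\delta$ is unobserved quality and the joint distribution of $(\alpha_i,\varepsilon_i)$ is unknown and nonparametric. We hold all observed characteristics fixed. They may therefore be endogenous, affect tastes and costs in any way, or be the same in every market. For any $J\ge2$ we prove three results.

1. Exogenous prices alone generically identify market-specific price counterfactuals (Theorem 1).
2. When prices are endogenous, cost shifters alone do so, under unknown conduct and nonseparable costs. A single shifter can be enough (Theorem 2).
3. Under Bertrand pricing, (1) can be replaced by any invertible demand system with Slutsky symmetry. Marginal costs are then generically identified, as are all price counterfactuals if firms sell one product each (Theorem 3).

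"Generic" refers only to the marginal density of $\delta$. The theorems hold for every demand system, supply relation and conditional law of cost shocks that meets our assumptions. Genericity achieves nothing by itself: without the economic restrictions, identification under exogenous prices fails for every density.

The intuition is a count. Demand in (1) has a symmetric Jacobian in quality and a symmetric Jacobian in price. Together these force it to solve the ultrahyperbolic equations of John (1938), whose solutions depend on $J+1$ variables. The joint density of shares and prices depends on $2J$ variables. The usual count of instruments considers only conditional means and misses this surplus. We turn the surplus into a proof using a finiteness theorem from differential algebra.

This paper relates to two literatures. The first studies demand identification. Earlier results that dispense with exogenous characteristics use proxies (BCHL), micro data (Berry and Haile 2024), or a price that enters only through the index, which excludes random price coefficients (Borusyak, Caceres Bravo and Hull 2025). Dunker, Hoderlein and Kaido (2022) recover random coefficients from exogenous characteristics, and Monardo (2026) relies on completeness. Fuertes-Pina (2026) identifies average elasticities under a control-function restriction. Allen and Rehbeck (2019) exploit symmetric Jacobians in a model without endogenous market-level shocks. Our results do not nest those of BCHL, who need neither symmetry nor smoothness.

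The second literature studies simultaneous equations. We use the change-of-variables approach of Matzkin (2008) and Berry and Haile (2018), but without a shifter for each equation. Chernozhukov, Galichon, Henry and Pass (2021) and Kono (2024) obtain identification from a gradient structure when the latent distribution is fixed; here it is unknown. Generic identification has precedents in Chiappori and Ekeland (2009), Andrews (2017) and Berry and Haile (2018). The idea of using a basis theorem to reduce infinitely many derivatives to finitely many comes from control theory (Sontag 1979; see also Ljung and Glad 1994).

Section 2 gives the main results and Section 3 treats Bertrand pricing. Section 4 discusses practice and Section 5 concludes. The Appendix contains the proofs.

## 2. Theory

### 2.1 Setup

There are $J\ge2$ products with quantities $S$ and prices $P$. Write $Y=(S,P)$ and $y=(s,p)$. Every statement is conditional on all observed characteristics. "Smooth" means $C^\infty$.

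**Assumption 1 (Demand).** $S=\sigma(\delta,P)$ with $\delta\in\mathbb R^J$. The map $(d,p)\mapsto(\sigma(d,p),p)$ is a smooth diffeomorphism between open sets $\mathcal W$ and $\mathcal Y$. Each set $\mathcal W_d=\{p:(d,p)\in\mathcal W\}$ is connected. The matrix $B=\partial\sigma/\partial p$ is symmetric and negative definite.

**Assumption 2 (Additive quality).** The matrix $A=\partial\sigma/\partial d$ is symmetric.

Model (1) with $\alpha_i>0$ has both symmetries whenever demand is smooth, because (McFadden 1981)
$$\sigma=\nabla_d\,\mathbb E\big[\max_ju_{ij}\big]=-\nabla_p\,\mathbb E\big[\max_ju_{ij}/\alpha_i\big].$$
If these expectations are infinite, subtract their integrands' values at a reference point. Random coefficients on characteristics are absorbed in $\varepsilon_i$, so mixed logit is included. Income effects are excluded.

Write $\delta(y)$ for inverse demand. A *demand curve* is a level set of $\delta(\cdot)$. The *price counterfactuals* are the quantities $\sigma(\delta(y),p')$ for $y\in\mathcal Y$ and $p'\in\mathcal W_{\delta(y)}$.

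A *structure* is a collection of functions and densities satisfying the assumptions of the result at hand. Each structure generates an open set $\mathcal O$ of observable values and a smooth positive conditional density $u$ on it, specified below. We assume that $\mathcal O$ is the interior of its closure, so that the distribution of the data determines $(\mathcal O,u)$. An object is *identified* at a structure if it is the same in every structure generating the same $(\mathcal O,u)$.

### 2.2 Identification strategy

It suffices to identify the price Jacobian. Let tildes denote a candidate structure, and regard all Jacobians as functions of $y$.

**Lemma 1.** If $\tilde B=B$ on $\mathcal Y$, the two structures have the same price counterfactuals.

*Proof.* Let $H(d,p)=\tilde\delta(\sigma(d,p),p)$. Differentiating $\tilde\sigma(H,p)=\sigma(d,p)$ gives
$$\partial H/\partial p=-\tilde A^{-1}\Delta,\qquad \Delta\equiv\tilde B-B. \tag{2}$$
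If $\Delta=0$, then $H(d,\cdot)$ is constant on $\mathcal W_d$. Hence $\tilde\sigma(H(d,p),p')=\tilde\sigma(H(d,p'),p')=\sigma(d,p')$. ∎

We next define genericity. Let $\mathcal S$ be the Schwartz space of smooth, rapidly decreasing functions on $\mathbb R^J$. For $h\in\mathcal S$, the *$h$-tilt* of a structure multiplies the density of $\delta$ by $e^{h(\delta)}$ and renormalizes it. Demand, supply, the instruments and the law of other shocks given $\delta$ are unchanged. Tilting preserves every assumption in this paper.

A *Hermite law* is the distribution of $\sum_\nu a_\nu\zeta_\nu\psi_\nu$. Here the $\psi_\nu$ are the Hermite functions, the $\zeta_\nu$ are independent standard normals, and the constants $a_\nu>0$ decrease faster than any power of $|\nu|$. A subset of $\mathcal S$ is *negligible* if it is meagre and has probability zero under every Hermite law.

**Definition.** An object is *generically identified* if, for every structure, it is identified at the $h$-tilt for all $h$ outside a negligible set.

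Thus an arbitrarily small random perturbation of any density of $\delta$ gives identification almost surely. The perturbation can be real-analytic.

The proofs share one argument. If $\Delta\ne0$, true and candidate demand curves cross. We choose a hypersurface $\{t=0\}$, where $t$ is an affine function of the true $\delta$, across which all of the candidate's unknown functions obey an evolution equation. Among the tilts that admit such a candidate, finitely many $t$-derivatives of $h$ on the hypersurface then determine all the others. These tilts form a negligible set.

### 2.3 A benchmark: exogenous prices

**Assumption 3.** $P$ is independent of $\delta$, and its support is the closure of an open set $\mathcal Z$. The shock $\delta$ has a smooth positive density $\mu$ on an open set $\mathcal D$, and $\mathcal W=\mathcal D\times\mathcal Z$.

Here $\mathcal O=\mathcal Y$ and
$$u(s\mid p)=\mu(\delta(y))/|\det A(y)|. \tag{3}$$

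Faithfulness fails in this setting. For any bounded nonconstant $\phi$, the function $P_1\,(\phi(\delta)-\mathbb E\phi(\delta))$ depends on price but has mean zero given $P$.

Without the symmetries, identification also fails for every $\mu$. Take a nonzero smooth $\psi$ with compact support in $\mathcal D$. The flow $\Xi_\tau$ of the vector field $\mu^{-1}(\partial_2\psi,-\partial_1\psi,0,\dots,0)$ preserves $\mu$. So $\sigma(\Xi_{p_1}(d),p)$ generates the same data as $\sigma$, with different price effects.

**Theorem 1.** Under Assumptions 1–3, price counterfactuals are generically identified.

The set $\mathcal Z$ may be arbitrarily small. Theorem 1 does not say whether a given density, such as the normal, is exceptional. The next result covers every density by making tastes generic instead.

**Proposition 1.** Let $\mathcal T\subset(0,\infty)\times\mathbb R^J$ be compact with nonempty interior, and let $\Lambda$ be the logit share function. For a distribution $F$ on $\mathcal T$, set $\sigma_F(d,p)=\int\Lambda(d+\varepsilon-\alpha p)\,dF(\alpha,\varepsilon)$. There is a weakly open and dense set of $F$ with the following property. Under Assumptions 1–3, price counterfactuals are identified at every structure whose demand is $\sigma_F$.

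The candidates in Proposition 1 need not be mixed logits.

### 2.4 Identification with endogenous prices

Now let $Z\in\mathbb R^{d_z}$, $d_z\ge1$, be a cost shifter and $\eta\in\mathbb R^J$ an unobserved cost shock. Equilibrium satisfies
$$\kappa(S,P)=C=\gamma(Z,\eta), \tag{4}$$
with $\kappa$ and $\gamma$ unknown, smooth and $\mathbb R^J$-valued. The leading case is that $C$ is marginal cost and $\kappa$ is price less the markup, under any form of conduct. Equation (4) also covers BCHL's separable pricing equation when its outer function is invertible. The restriction is that $Z$ and $\eta$ act through a $J$-dimensional index.

**Assumption 4 (Supply).**

(a) The support of $Z$ is the closure of an open set $\mathcal Z$. The pair $(\delta,\eta)$ is independent of $Z$ and has a smooth positive density $f$ on an open set $\mathcal U$.

(b) The maps $y\mapsto(\delta(y),\kappa(y))$ and $\eta\mapsto\gamma(z,\eta)$ are diffeomorphisms onto their images. Each $(\delta,\eta,z)\in\mathcal U\times\mathcal Z$ yields an equilibrium $Y(z)\in\mathcal Y$, and every point of $\mathcal Y$ arises this way.

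(c) At each $y$, some nonzero $(\dot s,\dot p)\in\ker D\kappa(y)$ has $\dot s\cdot\dot p\ge0$.

Part (c) says that supply does not slope downward in every direction. Let $\rho(\cdot,z)$ be the inverse of $\gamma(z,\cdot)$. The set $\mathcal O$ consists of the pairs $(Y(z),z)$, and
$$u(y\mid z)=g(\delta(y),\kappa(y)\mid z)\,|\det D(\delta,\kappa)(y)|, \tag{5}$$
where $g(d,c\mid z)=f(d,\rho(c,z))\,|\det\rho_c(c,z)|$ is the density of $(\delta,C)$ given $Z$.

**Assumption 5 (Relevance).**

(a) For each $y$, the vectors $\partial\gamma/\partial z_k$ span $\mathbb R^J$ as $k$ varies and $(z,\eta)$ ranges over the values that generate $y$.

(b) On a dense subset of $\mathcal O$, the vectors $\nabla_c\partial_z^\nu\log g$, $|\nu|\ge1$, span $\mathbb R^J$.

(c) There are $z,z'\in\mathcal Z$ and $b\in\mathbb R^J$ such that, for every $(\delta,\eta)$, $b\cdot P$ is strictly higher under $z'$ than under $z$.

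Parts (a) and (b) are finite-dimensional rank conditions. Part (c) is a monotone first stage in the spirit of Angrist, Graddy and Imbens (2000).

**Theorem 2.** Under Assumptions 1, 2, 4 and 5, price counterfactuals are generically identified.

**Example (one instrument).** Let $Z$ be a common input price, varying over an interval, and let $\log C_j=\lambda_j(Z)+\eta_j$. Suppose the $\lambda_j$ are analytic and strictly increasing, with linearly independent derivatives. Let $\eta\mid\delta$ be normal with fixed covariance $\Sigma$. Then
$$\partial_z\gamma=\operatorname{diag}(c)\lambda'(z),\qquad \nabla_c\partial_z^r\log g=\operatorname{diag}(c)^{-1}\Sigma^{-1}\lambda^{(r)}(z),$$
so Assumptions 5(a) and 5(b) hold for any $J$.

The remaining conditions hold, for instance, with logit demand and single-product Bertrand firms. There $\kappa_j=p_j-1/(\alpha(1-s_j))$, which gives 4(c). Also $\delta_j-\alpha\kappa_j=\log(s_j/s_0)+1/(1-s_j)$, and the right side is a diffeomorphism from the open simplex onto $\mathbb R^J$, which gives 4(b). With $\Theta=\operatorname{diag}((1-s_j)^{-2})$, the pass-through matrix is $I-\Theta(\Theta+\operatorname{diag}(1/s_j)+\mathbf 1\mathbf 1^\top/s_0)^{-1}$. Its entries are positive, which gives 5(c).

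## 3. Known conduct in place of additive quality

Theorem 2 restricts how quality enters utility and leaves conduct free. The reverse is also possible.

**Assumption 6 (Bertrand pricing).** Quantities are positive and the products are partitioned among firms in a known way. For each firm's product set $\mathcal J$ and each $j\in\mathcal J$,
$$s_j+\sum_{l\in\mathcal J}B_{jl}(y)\,(p_l-\kappa_l(y))=0. \tag{6}$$

**Theorem 3.** Under Assumptions 1, 4, 5(a), 5(b) and 6, marginal costs $\kappa$ are generically identified. If every firm sells one product, price counterfactuals are generically identified too.

Here $\delta$ may enter demand in any smooth invertible way. The demand model is thus a smooth version of BCHL's, with Slutsky symmetry and the law of demand added and the proxies removed.

## 4. Practical Implications

First, nonparametric identification of price counterfactuals does not require a characteristic that lacks a random coefficient. Nor does it require product sets that differ across markets. The results apply when the same products are sold everywhere.

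Second, the additional information comes from higher moments. With exogenous prices, a candidate fits the data when
$$\mathbb E\big[\phi(\tilde\delta)\,\{R(P)-\mathbb ER(P)\}\big]=0$$
for all bounded $\phi$ and $R$. BCHL interact recentered instruments with the residual $\tilde\delta$ itself. Theorem 1 shows that nonlinear functions of the residual can take the place of proxies. With endogenous prices our proof also uses (4), so it supports estimating demand and supply jointly.

Third, these are identification results only. The proofs use derivatives of high order and give no rates of convergence. Proxies, where available, may matter greatly for precision.

## 5. Conclusion

In the nonparametric random-coefficients model, price instruments generically identify market-specific price counterfactuals with no help from product characteristics. Under Bertrand pricing by single-product firms, Slutsky symmetry is enough. We do not know whether the exceptional sets in our theorems are empty. That question remains open, as does estimation.

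## Appendix A. Detailed Proofs

### A.1 Finite determination

We use the Ritt–Raudenbush basis theorem (Ritt 1950, Ch. IX; Kolchin 1973, Ch. III) in the following form.

> Let $\mathbb K$ be a field of characteristic zero with finitely many commuting derivations. Let $\Pi_0,\Pi_1,\dots$ be differential polynomials over $\mathbb K$ in finitely many indeterminates. Then there is $\ell\ge1$ such that every $\Pi_n$ has a power in the differential ideal generated by $\Pi_0,\dots,\Pi_{\ell-1}$.

Write $x=(t,x')$ with $t$ scalar, and let $\mathcal R=\mathbb R[[x]]$ be the ring of formal power series. Let $\mathcal R\{W\}$ be the polynomials over $\mathcal R$ in $W=(W_1,\dots,W_N)$ and its derivatives with respect to $x'$ only.

A *closed system* consists of elements $\Omega,\Phi_1,\dots,\Phi_N,\Psi$ of $\mathcal R\{W\}$. A *solution* is a $w\in\mathcal R^N$ such that $\Omega(w)$ has nonzero constant term and $\partial_tw_i=\Phi_i(w)/\Omega(w)$ for all $i$. Its *output* is $\Psi(w)/\Omega(w)$.

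**Lemma A.1.** For each closed system there is $\ell\ge1$ such that any two outputs $o,o'$ with $o-o'\in t^\ell\mathcal R$ are equal.

*Proof.* Differentiate the output repeatedly in $t$, commute $\partial_t$ past the $x'$-derivatives, and substitute the equations. This gives $\Psi_n\in\mathcal R\{W\}$ and integers $a_n$ such that $\partial_t^no=\Psi_n(w)/\Omega(w)^{a_n}$ for every solution.

Let $\mathbb K$ be the fraction field of $\mathbb R[[x']]$, with the derivations $\partial_{x'}$. Set $t=0$ in all coefficients, and define
$$\Pi_n=\Psi_n(W)\,\Omega(W')^{a_n}-\Psi_n(W')\,\Omega(W)^{a_n}\in\mathbb K\{W,W'\}.$$
Take $\ell$ from the basis theorem. For solutions $w,w'$, substituting $w|_{t=0}$ and $w'|_{t=0}$ is a homomorphism of differential rings into $\mathbb K$. It sends $\Pi_n$ to a nonzero multiple of $\partial_t^n(o-o')|_{t=0}$. If these vanish for $n<\ell$, they therefore vanish for all $n$. ∎

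**Lemma A.2.** Suppose that $d-d_0$ is a linear function of $x$ and that $t=\theta\cdot(d-d_0)$. For a closed system, let $\mathcal E$ be the set of $h\in\mathcal S$ for which the Taylor series of $e^{2h(d)}$ at $x=0$ is an output. Then $\mathcal E$ is negligible.

*Proof.* The pairs $(h,w)$ in question form a Borel subset of the Polish space $\mathcal S\times\mathcal R^N$, where $\mathcal R$ has the product topology. Its projection $\mathcal E$ is analytic. Hence $\mathcal E$ has the Baire property and is universally measurable (Kechris 1995, Theorems 21.6 and 21.10).

Let $\varphi(d)=t^\ell e^{-|d|^2/2}$, with $\ell$ from Lemma A.1. For $\epsilon\neq0$, the series of $e^{2(h+\epsilon\varphi)}-e^{2h}$ is a nonzero multiple of $t^\ell$. So $h$ and $h+\epsilon\varphi$ cannot both lie in $\mathcal E$, and the translates $\mathcal E+\epsilon\varphi$, $\epsilon\in\mathbb R$, are pairwise disjoint.

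Translation by $\epsilon\varphi$ preserves meagre sets. It also preserves the null sets of each Hermite law, since $\varphi$ is a finite combination of Hermite functions. There cannot be uncountably many disjoint sets of positive probability. Nor can a Polish space contain uncountably many disjoint nonmeagre sets with the Baire property. So $\mathcal E$ is null and meagre. ∎

### A.2 Closed lists

Fix a baseline structure with data $u_0$. Its $h$-tilt has data $u_0\,e^{h(\delta(y))}/n_h$, where $n_h=\mathbb Ee^{h(\delta)}$. Tildes denote a candidate that generates these data. The vector fields
$$M_i=\sum_j\tilde A_{ji}\partial_{s_j},\qquad L_l=\partial_{p_l}+\sum_j\tilde B_{jl}\partial_{s_j}$$
are the partial derivatives in the candidate's coordinates $(\tilde\delta,p)$.

A *chart* consists of a base point, taken from a fixed countable dense subset of $\mathcal O$, and a nonzero $\theta\in\mathbb Q^J$. Its coordinates $x=(t,x')$ are the true $(\delta,p)$, or $(\delta,p,z)$ when prices are endogenous. We center them at the base point and transform them linearly so that $t=\theta\cdot(\delta-\delta_0)$. With $v=(A^\top)^{-1}\theta$,
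$$dt=v^\top(ds-B\,dp),\qquad M_it=(\tilde A^\top v)_i,\qquad L_lt=(\Delta v)_l. \tag{7}$$

Consider a finite list of smooth functions built from the candidate. Call a function *expressible* if, near the base point, it is a rational function of the list's members and their $x'$-derivatives. The denominator must be nonzero at the base point. The coefficients must be smooth functions that depend only on the baseline structure and the chart.

Call the list *closed* if $e^{2h(\delta)}$ and the $t$-derivative of each member are expressible. The Taylor series of a closed list solve a closed system with output $e^{2h}$.

The formulas constructed below depend on the chart and on finitely many integer indices. They do not depend on $h$ or on the candidate. Only countably many closed systems therefore arise. Let $\mathcal E^*$ be the union of their sets from Lemma A.2. Then $\mathcal E^*$ is negligible, and **for $h\notin\mathcal E^*$, none of the lists below can be closed by these formulas.**

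We use two rules to close a list.

**Rule T.** Suppose a vector field $X$ has expressible coefficients, $Xt\ne0$ at the base point, and $Xw$ is expressible. Then $\partial_tw$ is expressible, because $Xw-(Xt)\partial_tw$ involves only $x'$-derivatives of $w$.

**Rule J.** Suppose Assumption 2 holds. The two symmetries give
$$\partial_{d_i}\partial_{p_l}\tilde\sigma_j=\partial_{d_i}\partial_{p_j}\tilde\sigma_l=\partial_{d_l}\partial_{p_j}\tilde\sigma_i=\partial_{d_l}\partial_{p_i}\tilde\sigma_j.$$
So John's operator $Q=M_iL_l-M_lL_i$ annihilates $\tilde\sigma$ and all its derivatives in $(\tilde\delta,p)$. It also annihilates every function of $\tilde\delta$.

Let the list contain the entries of $\tilde A$ and $\tilde B$ and their $t$-derivatives. If it also contains $w$ and $\partial_tw$, then $Qw-q\,\partial_t^2w$ is expressible, where by (7)
$$q=(\tilde Av)_i(\Delta v)_l-(\tilde Av)_l(\Delta v)_i.$$
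Thus $\partial_t^2w$ is expressible whenever $Qw=0$ and $q\neq0$ at the base point. Some pair $(i,l)$ has $q\ne0$ exactly when $v$ is not an eigenvector of $\tilde A^{-1}\Delta$.

### A.3 The scalar case

Rule J is unavailable when $\tilde A^{-1}\Delta$ is a multiple of the identity. The monotone first stage handles this case.

**Lemma A.3.** Let two structures generate the same data and satisfy Assumption 1, together with either Assumption 3 or Assumptions 4 and 5(c). If $\tilde A^{-1}\Delta=e(y)I$ on $\mathcal Y$, then $\Delta=0$.

*Proof.* The function $e$ is smooth, and $\partial H/\partial p=-eI$ by (2). For each $l$ choose $j\ne l$. Then $\partial_{p_l}e=-\partial_{p_j}\partial_{p_l}H_j=0$ in the coordinates $(d,p)$. As $\mathcal W_d$ is connected, $e=e(d)$ and
$$H(d,p)=H_0(d)-e(d)\,p. \tag{8}$$

Consider a candidate demand curve. The zeros of $e$ on it form a closed set. They also form an open set. Indeed, if $e(d)=0$, then by (8) the true curve with index $d$ lies inside the candidate curve, and both are locally graphs over an open set of prices. Candidate curves are connected, so the sign of $e$ is constant on each.

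Take $z,z',b$ from Assumption 5(c) for the true structure. Under Assumption 3, take any distinct $z,z'\in\mathcal Z$ and $b=z'-z$, and let $Y(z)=(\sigma(\delta,z),z)$. Define the bounded function
$$T(y)=\operatorname{sgn}(e(y))\arctan\big(b\cdot\tilde\delta(y)\big).$$
It is constant on candidate curves. The candidate structure therefore implies that $T(Y)$ has the same conditional mean at $z$ and at $z'$.

In the true structure, (8) gives $T(Y(z'))\le T(Y(z))$, with strict inequality when $e(\delta)\neq0$. So $e(\delta)=0$ almost surely. Since $e$ is continuous and $\delta$ has a positive density, $e\equiv0$. ∎

### A.4 Proof of Theorem 1

Let $h\notin\mathcal E^*$. Suppose that $\tilde A^{-1}\Delta$ is not scalar at some point. Its eigenvectors lie in finitely many proper subspaces, so some rational $\theta$ and some $(i,l)$ give $q\ne0$ there. By continuity, $q\ne0$ at a base point.

List the entries of $\tilde A$ and $\tilde B$, the function $w_0=n_h\tilde\mu(\tilde\delta)$, and the $t$-derivatives of all of these. By Rule J, every member has an expressible $t$-derivative. By (3),
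$$e^{2h(\delta)}=\left(\frac{w_0\det A}{\mu\det\tilde A}\right)^2,$$
where $\mu$ is the baseline density. The list is closed, a contradiction.

Hence $\tilde A^{-1}\Delta$ is scalar everywhere. Lemmas A.3 and 1 finish the proof. ∎

### A.5 Proofs of Theorems 2 and 3

**Step 1: the supply side.** Suppose that, at the base point, the candidate satisfies Assumption 5(b) with multi-indices $\nu_1,\dots,\nu_J$, each of order at most $r$. List:

- the entries of $\tilde A$ and $\tilde B$;
- the derivatives of $n_h\tilde f$ of orders $0,\dots,r+1$, evaluated at $(\tilde\delta(y),\tilde\rho(\tilde\kappa(y),z))$;
- the derivatives of $\tilde\rho$ of orders $1,\dots,r+2$, evaluated at $(\tilde\kappa(y),z)$.

Every derivative of $\log\tilde g$ of order $1,\dots,r+1$ is a rational function of these.

Let $R_j=\partial_z^{\nu_j}\log u_0$, which depends only on the baseline. Neither the tilt nor the Jacobian factor in (5) depends on $z$. Hence
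$$R_j(y,z)=(\partial_z^{\nu_j}\log\tilde g)(\tilde\delta(y),\tilde\kappa(y)\mid z).$$
Differentiating in $y$ gives
$$D_yR=\Gamma_d\,D\tilde\delta+\Gamma_c\,D\tilde\kappa.$$
The matrices $\Gamma_d$ and $\Gamma_c$ consist of derivatives of $\log\tilde g$, so they are expressible, and $\Gamma_c$ is nonsingular at the base point. Also $D\tilde\delta=\tilde A^{-1}(I,-\tilde B)$. Therefore $D\tilde\kappa$ is expressible. By (5), so is
$$e^{2h(\delta)}=\big(n_h\tilde f\,\det\tilde\rho_c\,\det D(\tilde\delta,\tilde\kappa)\,/\,u_0\big)^2.$$

Let $E_m$ and $E'_l$ be the partial derivatives with respect to $\tilde\delta_m$ and $\tilde\kappa_l$ in the coordinates $(\tilde\delta,\tilde\kappa)$. They are the columns of $D(\tilde\delta,\tilde\kappa)^{-1}$, so their coefficients are expressible. The same holds for
$$V_k=\partial_{z_k}-\sum_l(\tilde\rho_c^{-1}\tilde\rho_{z_k})_l\,E'_l,$$
which is the candidate's equilibrium response to $z_k$.

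The field $E_m$ annihilates the listed derivatives of $\tilde\rho$. The field $V_k$ annihilates $\tilde\delta$ and $\tilde\rho(\tilde\kappa,z)$, and hence the listed derivatives of $\tilde f$. By Rule T, both groups have expressible $t$-derivatives provided that, for some $m$ and $k$,
$$E_mt\ne0\quad\text{and}\quad V_kt\neq0 \tag{9}$$
at the base point. It then remains only to close the entries of $\tilde A$ and $\tilde B$.

**Step 2: choosing the chart.** Let $y_1$ be a point with $\Delta(y_1)\ne0$. We show that (9) can be arranged for every rational $\theta$ outside two proper subspaces.

By Assumption 4(c), some nonzero $(\dot s,\dot p)\in\ker D\tilde\kappa(y_1)$ has $\dot s\cdot\dot p\ge0$. Since $B$ is negative definite, $\dot s\ne B\dot p$. By (7), $dt$ is nonzero on this vector for $\theta$ outside a hyperplane. The $E_m$ span $\ker D\tilde\kappa$, so some $E_mt\ne0$.

For $\theta$ outside another proper subspace, $\Delta v\neq0$. By (7), $dt$ is then nonzero on the tangent space of the candidate demand curve, which the $E'_l$ span. Since $-\tilde\rho_c^{-1}\tilde\rho_{z_k}=\partial\tilde\gamma/\partial z_k$, Assumption 5(a) gives $z_1$ and $k$ with $V_kt\ne0$ at $(y_1,z_1)\in\mathcal O$.

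These conditions are open, and Assumption 5(b) holds on an open dense set. So there are base points arbitrarily close to $(y_1,z_1)$ at which Step 1 applies and (9) holds.

**Proof of Theorem 2.** Let $h\notin\mathcal E^*$, and suppose that $\tilde A^{-1}\Delta$ is not scalar at $y_1$. Choose $\theta$ as in Step 2 and also so that $q\ne0$ at $y_1$ for some $(i,l)$. This excludes only finitely many proper subspaces. Choose the base point close enough that $q\neq0$ there.

Add the $t$-derivatives of the entries of $\tilde A$ and $\tilde B$ to the list in Step 1. Rule J closes the list, a contradiction. So $\tilde A^{-1}\Delta$ is scalar everywhere, and Lemmas A.3 and 1 apply. ∎

**Proof of Theorem 3.** Let $h\notin\mathcal E^*$ and fix a firm $\mathcal J$. Let $\pi\in\mathbb R^J$ equal the candidate markup $p-\tilde\kappa$ on $\mathcal J$ and zero elsewhere. Suppose that $\Delta\pi\ne0$ at some $y_1$.

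Set $X=\sum_l\pi_lL_l$. By (7), $Xt=v^\top\Delta\pi$. We may therefore choose the chart in Step 2 so that also $Xt\ne0$ at the base point. Then $L_jt\ne0$ there for some $j\in\mathcal J$.

Use the list in Step 1. The vector $\pi$ is expressible, since (6) gives $\pi_{\mathcal J}=-\tilde B_{\mathcal J\mathcal J}^{-1}s_{\mathcal J}$. Its first derivatives are expressible because $D\tilde\kappa$ is. Apply $L_i$ to the candidate's equation (6) for product $j$, and use $L_i\tilde B_{jl}=L_l\tilde B_{ji}$:
$$X\tilde B_{ji}=-\tilde B_{ji}-\sum_l\tilde B_{jl}\,L_i\pi_l.$$
By Rule T and symmetry, $\partial_t\tilde B_{ij}$ is expressible for every $i$. So all first derivatives of $\tilde B_{ij}$ are expressible.

Equality of mixed partial derivatives gives, for all $i$ and $l$,
$$L_j\tilde B_{il}=L_l\tilde B_{ij},\qquad L_j\tilde A_{il}=M_l\tilde B_{ij}.$$
The right sides are expressible. Rule T with the field $L_j$ closes the list, a contradiction.

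Thus $B\pi=\tilde B\pi$ on $\mathcal Y$, so $\pi$ solves the true first-order conditions (6). As $B_{\mathcal J\mathcal J}$ is nonsingular and the firm was arbitrary, $\tilde\kappa=\kappa$.

If $\mathcal J=\{j\}$, then $\pi_j=-s_j/\tilde B_{jj}\ne0$, so column $j$ of $\Delta$ vanishes. When all firms sell one product, $\Delta=0$ and Lemma 1 applies. ∎

### A.6 Proof of Proposition 1

**Step 1: Taylor polynomials.** Under the two symmetries, $\partial_d^\beta\partial_p^{\beta'}\sigma_j$ depends only on $|\beta'|$ and on the multi-index $\omega=\beta+\beta'+\mathbf e_j$. Let $\mathcal P_k$ be the space of homogeneous polynomial maps of degree $k$ with both symmetries. Its elements are determined by coordinates indexed by $(\omega,r)$, where $|\omega|=k+1$ and $r=|\beta'|\le k$.

The map $\xi\,(\xi\cdot(d-ap))^k/k!$, for $\xi\in\mathbb R^J$ and $a\in\mathbb R$, lies in $\mathcal P_k$ and has coordinates $\xi^\omega(-a)^r$. These monomials are linearly independent. Hence these maps span $\mathcal P_k$, and
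$$\dim\mathcal P_k=(k+1)\binom{k+J}{J-1}.$$
The space $\mathcal P_{\le k}$ of degree-$k$ Taylor polynomials thus has dimension of exact order $k^{J+1}$.

**Step 2: counting solutions.** Two structures with the same data satisfy
$$\log\mu(\delta(y))-\log|\det A|=\log\tilde\mu(\tilde\delta(y))-\log|\det\tilde A|. \tag{10}$$
Consider degree-$k$ Taylor polynomials of $(\sigma,\tilde\sigma,\log\mu,\log\tilde\mu)$ at the points corresponding to some $y$. Let $\mathcal V_k$ be the set of those for which $A$ and $\tilde A$ are nonsingular, $\tilde A^{-1}\Delta$ is not scalar, and the $y$-derivatives of (10) of orders $1,\dots,k-1$ hold. This set is semialgebraic and does not depend on the points of expansion.

Let $n=k-1\ge2$. Given everything else, the equations of order $n$ are affine in the top-degree terms of $(\sigma,\tilde\sigma)$, which lie in $\mathcal P_k^2$. Write $\xi=Av$. The spanning map from Step 1, added to $\sigma$, changes the degree-$n$ part of $\log|\det A|$ by
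$$(v^\top Av)\,\frac{(\chi(v,a)\cdot y)^n}{n!},\qquad \chi(v,a)=\big(v,\,-(B+aA)v\big).$$
The same holds with tildes. The rank of the order-$n$ equations is therefore the dimension of the space of pairs $(\phi\circ\chi,\ \phi\circ\tilde\chi)$, as $\phi$ ranges over forms of degree $n$ on $\mathbb R^{2J}$.

The second components alone span a space of dimension $r_n=(n+1)\binom{n+J-1}{J-1}$. Next, the quadratic forms
$$\phi_{il}(v,v')=(\tilde Av)_i(v'+\tilde Bv)_l-(\tilde Av)_l(v'+\tilde Bv)_i$$
vanish on $\tilde\chi$. At least one does not vanish identically on $\chi(\cdot,0)$, because $\tilde A^{-1}\Delta$ is not scalar. Its multiples add $r_{n-2}$ to the rank.

The admissible top-degree terms thus form a set of dimension at most $2\dim\mathcal P_k-r_{k-1}-r_{k-3}=O(k^{J-1})$. The top-degree terms of the two log densities add $O(k^{J-1})$ dimensions. By induction on $k$, $\dim\mathcal V_k=O(k^J)$.

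For large $k$, the projection of $\mathcal V_k$ on the $\sigma$ component has smaller dimension than $\mathcal P_{\le k}$. It therefore lies in the zero set of a nonzero polynomial $\Pi$. For these facts on semialgebraic dimension, see Bochnak, Coste and Roy (1998, §2.8).

**Step 3: mixed logit.** Let $G(\varepsilon)=\log(1+\sum_je^{\varepsilon_j})$. The Taylor polynomial of $\Lambda(d+\varepsilon-\alpha p)$ at the origin has coordinates $(-\alpha)^r\partial^\omega G(\varepsilon)$.

These functions satisfy no nontrivial affine relation on $\mathcal T$. By analyticity, a relation would hold for all $(\alpha,\varepsilon)$, and hence separately for each power of $\alpha$. For very negative $\varepsilon$ we have $G=\sum_{\nu\in\mathbb N^J\setminus\{0\}}g_\nu e^{\nu\cdot\varepsilon}$ with every $g_\nu\ne0$. The relation would then have zero constant term, and its coefficients would define polynomials vanishing on $\mathbb N^J\setminus\{0\}$. Such polynomials are zero.

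So, as $F$ varies, the Taylor polynomials of $\sigma_F$ at the origin fill a convex set with nonempty interior in $\mathcal P_{\le k}$. The value of $\Pi$ at this Taylor polynomial is weakly continuous in $F$, polynomial along line segments, and not identically zero. It is therefore nonzero on an open dense set of $F$.

For such $F$, analyticity of $\sigma_F$ makes $\Pi$ nonzero at a dense set of expansion points $(d,p)$. At each of them, Step 2 forces $\tilde A^{-1}\Delta$ to be scalar, whatever the densities $\mu$ and $\tilde\mu$. By continuity it is scalar everywhere. Lemmas A.3 and 1 finish the proof. ∎
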